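\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Pq}{\mathsf P}
\newcommand{\Eq}{\mathsf E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Order versus Disorder for Quantum Ising Models, Percolation\\ and Contact Processes in a Random Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the ground state of the transverse-field Ising model, space-time percolation and the contact process on $\Z^d$, with i.i.d.\ transverse fields (or recovery rates) $\delta_x$ and i.i.d.\ couplings $\lambda J_e$. Rare sites with a very weak field can order these models for every $\lambda>0$. We determine when this happens. Provided that $\log^+\delta$ and $\log^+(1/J)$ are integrable, each of the models has a disordered phase if and only if
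\[
\int_1^\infty\big(t^d\,\P(X>t)\big)^{2/(d+1)}\,\frac{dt}{t}<\infty
\]
for both $X=\log^+(1/\delta)$ and $X=\log^+J$. This closes the gap between Klein's sufficient condition, which asks for more than $4d^2$ moments of $X$, and the necessary conditions of Aizenman, Klein and Newman, of Andjel, and of Newman and Volchan. The main step is a deterministic theorem on graphs of bounded degree, proved by a renormalisation of the strong sites.
\end{abstract}

\section{Introduction and statement of results}

This paper is about the question of how much quenched randomness a lattice model can bear before it loses its weak-coupling phase. We answer it for three models that share a graphical representation in $\Z^d\times\R$, in which the randomness is constant in the time direction.

The \emph{environment} consists of two independent i.i.d.\ families with values in $(0,\infty)$: the fields $\delta_x$, indexed by the sites of $\Z^d$, and the couplings $J_e$, indexed by the nearest-neighbour edges. We write $\P,\E$ for its law and $\delta,J$ for generic members of the two families. A parameter $\lambda>0$ sets the overall strength of the interaction.

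\begin{itemize}
\item In \emph{space-time percolation}, the line $\{x\}\times\R$ is cut at rate $\delta_x$, and the two lines at the ends of an edge $e$ are joined by bridges at rate $\lambda J_e$. Let $\theta_n(\lambda)$ be the probability, given the environment, that $(0,0)$ is connected to $\{x:|x|_1=n\}\times\R$. The model is \emph{ordered} if $\inf_n\theta_n(\lambda)>0$.

\item The \emph{quantum Ising model} in $\Lambda_n=\{x:|x|_1<n\}$ has Hamiltonian
\[
-\frac\lambda2\sum_{e=\{x,y\}:\,e\cap\Lambda_n\ne\emptyset}J_e\,\sigma^{(3)}_x\sigma^{(3)}_y-\sum_{x\in\Lambda_n}\delta_x\,\sigma^{(1)}_x ,
\]
where $\sigma^{(1)},\sigma^{(3)}$ are Pauli matrices and $\sigma^{(3)}_y=1$ for $y\notin\Lambda_n$. Let $m_n(\lambda)$ be the expectation of $\sigma^{(3)}_0$ in the ground state. The model is \emph{ordered} if $\inf_nm_n(\lambda)>0$.

\item In the \emph{contact process}, an infected site $x$ recovers at rate $\delta_x$ and passes the infection along each incident edge $e$ at rate $\lambda J_e$. The model is \emph{ordered} if an infection started at the origin survives with positive probability.
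\end{itemize}

A model that is not ordered is called \emph{disordered}. In a constant environment all three models are disordered for small $\lambda$. In a random environment, a site with small $\delta_x$ keeps its state for a time $1/\delta_x$, and so its influence reaches to a distance of order $\log(1/\delta_x)$. A large coupling has a similar effect. The existence of a disordered phase therefore depends on the tails of
\[
X=\log^+(1/\delta)\qquad\text{and}\qquad X'=\log^+J .
\]
Table~\ref{tab} lists the earlier results. For $d\ge2$ the best sufficient condition known to us is that of Klein \cite{Klein}. In the plane it requires moments of order about $19.8$, whereas the known obstructions concern the second moment.

\begin{table}[h]
\centering\small
\caption{Earlier conditions on the environment.}\label{tab}
\begin{tabular}{llll}
Dimension & Condition & Conclusion & Reference\\ \hline
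$d\ge1$ & an exponential moment of $X$, constant $J$ & disorder for small $\lambda$ & \cite{CKP}\\
$d\ge1$ & moments of order $>2d^2\big(1+\sqrt{1+1/d}+\frac1{2d}\big)$ & disorder for small $\lambda$ & \cite{Klein}\\
$d=1$ & first moments & disorder for small $\lambda$ & \cite{AKN,Lig91}\\
$d\ge2$ & tail of $X$ heavier than $t^{-d}$ & order for all $\lambda$ & \cite{AKN,Andjel}\\
$d=1$ & $t\,\P(X>t)\to\infty$, bounded $\delta$, constant $J$ & order for all $\lambda$ & \cite{NV}\\ \hline
\end{tabular}
\end{table}

For a non-negative random variable $Y$ put
\[
I_d(Y)=\int_1^\infty\big(t^d\,\P(Y>t)\big)^{2/(d+1)}\,\frac{dt}t .
\]

\begin{theorem}[Order vs.\ disorder in a random environment]\label{thm:main}
Let $d\ge1$.
\begin{enumerate}
\item[(a)] Suppose that $I_d(X)+I_d(X')<\infty$. For every $\mu>0$ there is a non-random $\lambda_0>0$ such that, almost surely,
\[
m_n(\lambda)\le\theta_n(\lambda)\le e^{-\mu n}\qquad\text{for all $\lambda\le\lambda_0$ and all large $n$.}
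\]
All three models are almost surely \emph{disordered} for small $\lambda$.
\item[(b)] Suppose that $I_d(X)+I_d(X')=\infty$ and that $\log^+\delta$ and $\log^+(1/J)$ are integrable. Then, almost surely, all three models are \emph{ordered} for every $\lambda>0$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remarks:}
\begin{itemize}
\item $\mathbf{d\ge2}$: Moments of any order greater than $d$ suffice for a disordered phase, and moments of order $d$ do not. For example, if $J=1$, $\delta\le1$ and $\P(X>t)\asymp t^{-d}(\log t)^{-\alpha}$, then there is a disordered phase exactly when $\alpha>(d+1)/2$.
\item $\mathbf{d=1}$: The criterion reads $\E X+\E X'<\infty$. Part (b) replaces the tail condition of Newman and Volchan \cite{NV} for the contact process by $\E X=\infty$.
\item \textbf{Any dimension}: The integrability assumption in (b) concerns the opposite tails of $\delta$ and $J$, and holds if $\delta$ is bounded and $J$ is constant. It is not used in (a). Part (a) follows from Theorem~\ref{thm:det}, which applies to a deterministic environment on any graph of bounded degree. We do not study the rate of decay in the time direction.
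\end{itemize}

We take the notion of dominant vertices from the method by which Gracar, Heydenreich, M\"onch and M\"orters \cite{GHMM}, building on Berger \cite{Berger}, prove transience of weight-dependent random connection models. At each scale they keep only the \emph{dominant} vertices, whose weight exceeds a threshold growing with the scale, and they treat a passage through a weaker \emph{connector} as a long edge between dominant vertices. For (b) we thread a path through dominant vertices of many scales. For (a), which is the main contribution, similar long edges appear in an upper bound. We remove the connectors scale by scale, and dominate what remains by long-range percolation on the lines of the dominant vertices.

Several other ideas are borrowed. The removal of weak sites and the merging of strong ones is the picture behind the strong-disorder renormalisation group \cite{Fisher} and behind cumulative merging \cite{MS}. Defects whose intensities add when they meet, and drop by one per scale, appear in the one-dimensional environments of \cite{Hoffman,KSV}. Our merging rule is a variant of the moat-growing algorithm of Goemans and Williamson \cite{GW} for prize-collecting Steiner trees. It allows us to pass through infinitely many scales while losing only a constant factor in total.

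These arguments reduce the problem to the linear growth of greedy lattice animals and paths \cite{CGGK,Martin}. Ganguly, Ginsburg and Nam \cite{GGN} showed that a second moment does not suffice for linear growth in the plane, and Baslingker, Spivak and Vir\'ag \cite{BSV1,BSV2} recently found the exact tail condition. We claim no novelty for this geometric criterion. We prove the two forms that we need, Lemmas~\ref{lem:dominant} and~\ref{lem:animals}, to keep the paper self-contained.

\paragraph{Overview of the paper.}
Section~\ref{sec:model} relates the three models and provides a comparison lemma. Part (b) is proved in Section~\ref{sec:order} and part (a) in Section~\ref{sec:disorder}. The appendix contains the bound on lattice animals. For a function $w$ on sites we write $w(A)=\sum_{x\in A}w(x)$.

\section{The space-time percolation model}\label{sec:model}

\paragraph{Construction.}
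Let $G$ be a connected graph of bounded degree with rates $\delta_x$ and $\lambda J_e$. Cuts and bridges are independent Poisson processes on $\R$ with these rates. A path may move up or down along a line without meeting a cut, and may cross a bridge in either direction. We write $\Pq,\Eq$ for probability and expectation when the environment is fixed. Given a root $o$, let $\theta_n(\lambda)$ be the probability that $(o,0)$ is connected to a line at graph distance $n$ from $o$.

\paragraph{Comparison of the models.}
In the graphical construction of the contact process the cuts are recovery marks, and each edge carries arrows of rate $\lambda J_e$ in each direction. Regard all arrows as bridges. A surviving infection almost surely leaves every finite set, so
\begin{equation}\label{eq:cp}
\Pq(\text{the contact process survives})\le\theta_n(2\lambda)\qquad\text{for all }n .
\end{equation}
Conversely, on $\Z^d$ an infection that reaches infinitely many sites survives almost surely. Indeed, it is dominated by first-passage percolation with i.i.d.\ strictly positive passage times, which reaches only finitely many sites in finite time.

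By the Fortuin--Kasteleyn representation \cite{AKN,CKP}, see also \cite{BG}, $m_n(\lambda)$ is the probability that $(0,0)$ is connected to the boundary in the wired continuum random-cluster model with $q=2$, cut rates $\delta_x$ and bridge rates $\lambda J_e$. By the comparison inequalities \cite{AKN}, this model lies stochastically between percolation with rates $(2\delta_x,\lambda J_e/2)$ and percolation with rates $(\delta_x,\lambda J_e)$. After rescaling time this gives
\begin{equation}\label{eq:fk}
\theta_n(\lambda/4)\le m_n(\lambda)\le\theta_n(\lambda).
\end{equation}
Thus it suffices to prove (a) for percolation and (b) for the contact process.

\paragraph{Levels.}
For a non-negative random variable $Y$ and $k\ge0$ put
\begin{equation}\label{eq:gk}
p_k=\P(2^k\le Y<2^{k+1}),\qquad g_k=(2^{kd}p_k)^{2/(d+1)} .
\end{equation}
Then $I_d(Y)<\infty$ if and only if $\sum_kg_k<\infty$. This follows by comparing the integral with a dyadic sum and using
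\[
g_k\le\big(2^{kd}\,\P(Y\ge2^k)\big)^{2/(d+1)}\le\sum_{l\ge k}2^{-2d(l-k)/(d+1)}g_l .
\]

\paragraph{Removing connectors.}
We use the BK inequality \cite{BK} and the following relative of it. Its proof is the edge-splitting argument of \cite{BK,McD}.

\begin{lemma}\label{lem:remove}
Consider independent bond percolation on a countable multigraph whose vertex set is the disjoint union of $W$ and $W'$. For distinct $u,v\in W$, let $\pi(u,v)$ be the probability that they are joined by an open path with at least two edges and with all inner vertices in $W'$. Delete $W'$ and add, independently for each pair $\{u,v\}$, an edge that is open with probability $\pi(u,v)$. This does not decrease the probability that a given vertex of $W$ is connected to a given subset of $W$.
\end{lemma}

\begin{proof}
By exhaustion we may assume that the graph is finite. Give each pair $f\subset W$ its own configuration $\omega^f$ on the edges that meet $W'$. Let $F$ be the event that the connection is made by a self-avoiding path whose edges inside $W$ are open, and whose excursions into $W'$ are each open in $\omega^f$, where $f$ is the pair of endpoints of the excursion. If all $\omega^f$ coincide, $F$ is the original event. If they are independent, $F$ implies the connection in the new model.

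We pass from the first case to the second one edge at a time. Fix an edge $e$ and condition on the variables of all other edges. A self-avoiding path uses $e$ at most once. Hence $F$ is certain, or impossible, or the event that $\omega^f_e=1$ for at least one $f$ in some non-empty set. In no case does its probability decrease when the $\omega_e^f$ are made independent.
\end{proof}

\section{Order}\label{sec:order}

We show that the contact process survives on a single, well-chosen path. We first give a summability criterion for survival on a path, and then construct a path that meets it.

\subsection{Survival along a path}

Consider the contact process on $\{0,1,2,\dots\}$ with recovery rate $\delta_i$ at $i$, and infection rate $\lambda_i$ in both directions between $i-1$ and $i$. Put
\[
\rho_i=\Big(1+\frac{\delta_i}{\lambda_i}\Big)^2-1,\qquad
\Sigma=\sum_{i\ge1}\frac{2(\lambda_i+\delta_i)}{\lambda_i^2}\prod_{l=1}^{i-1}\rho_l .
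\]
The factor $\rho_i$ appears in Liggett's work \cite{Lig92}, where survival in an i.i.d.\ environment is derived from $\E\rho_i<1$. We need a statement for a fixed environment.

\begin{lemma}\label{lem:path}
With probability at least $e^{-\delta_0\Sigma}$, the infection started at $0$ reaches every site.
\end{lemma}

\begin{proof}
Fix $n\ge1$. Discard the sites beyond $n$, remove the recovery marks at $n$, and use the graphical construction for all real times. Let $\cM_i$ be the set of recovery times of $i$. Let $\cL_i$ and $\cR_i$ be the times of the arrows $i\to i-1$ and $i-1\to i$.

We define \emph{dual paths} on $\{1,\dots,n\}\times\R$, where line $i$ is thought of as lying between the sites $i-1$ and $i$. From $(i,t)$ a dual path may move
\begin{itemize}
\item up to $(i,t')$ if $\cL_i\cap(t,t']=\emptyset$, or down to $(i,t')$ if $\cR_i\cap[t',t)=\emptyset$;
\item to $(i+1,t)$ if $t\in\cM_i$, or to $(i-1,t)$ if $i\ge2$.
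\end{itemize}
For $Q\subset\R$ let $C_i(Q)$ be the set of points reachable from $\{i\}\times Q$ using only the lines $i,\dots,n$, and let $c_i(Q)\subset\R$ be its trace on line $i$. Moves to the left are free, so $c_i(\{t\})$ is an open interval containing $t$. Let $s_i=\Eq|c_i(\{0\})|$. Then $s_n=2/\lambda_n$, and we claim that
\begin{equation}\label{eq:rec}
s_i\le\frac{2(\lambda_i+\delta_i)}{\lambda_i^2}+\rho_is_{i+1}\qquad\text{for }i<n .
\end{equation}

To see this we grow a closed interval $I$ and a finite set $Q\subset\cM_i$ in rounds, starting from $I=\{0\}$ and $Q=\emptyset$. In each round we scan upwards from $\max I$ to the next point of $\cL_i\cup\cM_i$. If that point is in $\cL_i$, we also scan downwards from $\min I$ to the next point of $\cR_i\cup\cM_i$. The scanned intervals are added to $I$. If no point of $\cM_i$ was found, we stop. Otherwise we add the point $t\in\cM_i$ to $Q$, add the closure of $c_{i+1}(\{t\})$ to $I$, and start a new round.

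When we stop, $\max I\in\cL_i$ and $\min I\in\cR_i$. Almost surely every point of $\cM_i\cap I$ lies in $c_{i+1}(Q)$, which is contained in the interior $I^\circ$. So $(\{i\}\times I^\circ)\cup C_{i+1}(Q)$ is closed under dual moves on the lines $i,\dots,n$, and $c_i(\{0\})\subset I$.

Each scan examines only marks that have not been seen before. A round is therefore the last with conditional probability $(\lambda_i/(\lambda_i+\delta_i))^2=1/(1+\rho_i)$. The expected scanned length is at most $2(1+\rho_i)/(\lambda_i+\delta_i)$, which is the first term in \eqref{eq:rec}. The expected number of points added to $Q$ is $\rho_i$.

When $t$ is added to the current set $Q$, the interval $I$ grows further by at most $|c_{i+1}(\{t\})\setminus c_{i+1}(Q)|$. The points of this difference are reached from $(i+1,t)$ by dual paths that avoid $C_{i+1}(Q)$. So far, marks of index greater than $i$ have been revealed only in the closure of $C_{i+1}(Q)$. If we resample them there, we get a fresh Poisson configuration in which those paths are almost surely still allowed. The expected growth is thus at most $s_{i+1}$. This proves \eqref{eq:rec}, and so $s_1\le\Sigma$.

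Now let $O_i$ be the trace of $C_1(\cM_0)$ on line $i$. These sets are open and $O_1\supset\dots\supset O_n$. The components of $O_i$ begin at points of $\cR_i$ and end at points of $\cL_i$. Hence $r(t)=\#\{i:t\in O_i\}$ jumps only along arrows. Moreover $t\notin\cM_{r(t)}$, since otherwise $t\in O_{r(t)+1}$. So $r$ is an infection path defined for all times. The process $\cM_0$ is independent of the sets $c_1(\{t\})$. By Jensen's inequality and stationarity,
\[
\Pq(r(0)=0)=\Eq\exp\big(-\delta_0\,|\{t:0\in c_1(\{t\})\}|\big)\ge e^{-\delta_0s_1}.
\]
An infinite infection path almost surely visits $n$ at some positive time. Up to its first such visit it is also a path of the original process. Letting $n\to\infty$ completes the proof.
\end{proof}

\subsection{A path through dominant vertices}

We start from a straight line and bend it towards the dominant vertex of each of a family of thin boxes. We do this first for the largest weights and then for smaller ones. The squared slopes of the successive corrections add up, which is the source of the exponent $2/(d+1)$. A lattice path is \emph{directed} if its steps belong to $\{\mathbf e_1,\dots,\mathbf e_d\}$.

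\begin{lemma}\label{lem:dominant}
Let $d\ge2$ and let $(Y_z)_{z\in\Z^d}$ be i.i.d.\ and non-negative with $I_d(Y_0)=\infty$. For every $K$ there are $n\in\N$ and a random directed path $x_0=0,\ x_1=\mathbf e_1,\dots,x_{dn}=(n,\dots,n)$, depending only on the $Y_z$ with $0<z_1<n$, such that
\[
\E\sum_{0<i<dn}Y_{x_i}\1\{x_{i+1}=x_i+\mathbf e_1\}\ge Kn .
\]
\end{lemma}

\begin{proof}
Recall \eqref{eq:gk} and let $\Gamma$ be large. Choose a finite set $\mathcal K$ of levels $k$, each with $p_k>0$ and $2^{k/2}\ge\sqrt{8\Gamma}\,d^{d/2}$, such that $\sum_{k\in\mathcal K}g_k\ge\Gamma$. We use the $p_k$ only as lower bounds for probabilities, so we may decrease them until this sum equals $\Gamma$. For $k\in\mathcal K$ put
\[
s_k=\Big(\frac{g_k}{8\Gamma}\Big)^{1/2},\qquad \ell_k=\big\lceil(s_k^{d-1}p_k)^{-1/d}\big\rceil .
\]
Then $\sum_ks_k^2=1/8$. Since $g_k^{1/2}/p_k\ge2^{k/2}$, we also have $s_k\ell_k\ge(s_k/p_k)^{1/d}\ge\sqrt d$. Let $n$ be a common multiple of the numbers $3\ell_k$.

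Describe a site $z$ by $t=z_1$ and $y=(z_2-z_1,\dots,z_d-z_1)$. We construct a piecewise linear function $f\colon[0,n]\to\R^{d-1}$ with $f(0)=f(n)=0$, together with a set of \emph{corners} in $[0,n]$. We start with $f=0$ and no corners, and treat the levels $k\in\mathcal K$ in decreasing order.

At level $k$, divide $[0,n]$ into windows of length $3\ell_k$. A window is \emph{usable} if it has no corner in its interior and $|f'|\le1/2$ on it. Its \emph{box} is the set of sites $(t,y)$ with $t$ in the middle third of the window and $|y-f(t)|\le s_k\ell_k$. If the largest weight in the box of a usable window is at least $2^k$, call the site that carries it \emph{dominant}, breaking ties by a fixed rule. Add to $f$ the tent function, supported on the window, that makes the graph of $f$ pass through this site. The two ends of the window and the apex of the tent become corners. Later tents vanish at the corners, so dominant sites stay on the graph.

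A tent of level $k$ has slope at most $s_k$, so $|f'|\le1$ throughout. Its derivative has mean zero on a window where $f'$ was constant. Therefore, at all stages,
\[
\int_0^n|f'|^2\le n\sum_ks_k^2=\frac n8 .
\]
In particular $|f'|>1/2$ on at most half of $[0,n]$. Let $N_k$ be the number of dominant sites chosen at level $k$ and $N_{>k}=\sum_{l>k}N_l$. At least $n/(6\ell_k)-3N_{>k}$ windows are usable at level $k$.

The construction before level $k$ depends only on the variables $Y_z\1\{Y_z\ge2^{k+1}\}$. Given these, the events $\{Y_z\ge2^k\}$ are independent and have probability at least $p_k$. A box has at least $c'\ell_k(s_k\ell_k)^{d-1}\ge c'/p_k$ sites, with $c'=c'(d)>0$. With $c=1-e^{-c'}$ we get
\[
\E N_k\ge \frac{cn}{6\ell_k}-3\,\E N_{>k}.
\]
Multiply by $2^k$, sum over $k\in\mathcal K$, and use $\sum_k2^kN_{>k}\le\sum_k2^kN_k$. This gives
\[
4\,\E\sum_k2^kN_k\ge\frac{cn}6\sum_k\frac{2^k}{\ell_k}\ge\frac{cn}{12}\sum_kg_k\,(8\Gamma)^{-\frac{d-1}{2d}}\ge\frac{cn}{36}\,\Gamma^{\frac{d+1}{2d}} .
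\]
List $0$, the dominant sites and $(n,\dots,n)$ in the order of their first coordinates, which are distinct. Since $|f'|\le1$, all coordinates are non-decreasing along the list. Join consecutive sites, by a fixed rule, with directed paths whose first step is $\mathbf e_1$. The claim follows for large $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
By monotonicity it suffices to treat a fixed $\lambda>0$. For a self-avoiding path $x_0=0,x_1,\dots$ with edges $e_i=\{x_{i-1},x_i\}$, we apply Lemma~\ref{lem:path} with $\delta_i=\delta_{x_i}$ and $\lambda_i=\lambda J_{e_i}$. Put $V_i=\log^+\delta_{x_i}+\log^+(1/J_{e_i})$. There is a constant $C_\lambda\ge 0$ such that
\begin{equation}\label{eq:logs}
\log\rho_i\le C_\lambda+2V_i-\log^+(1/\delta_{x_i})-\log^+J_{e_i},\qquad
\log\frac{2(\lambda_i+\delta_i)}{\lambda_i^2}\le C_\lambda+2V_i .
\end{equation}
If $d=1$, take $x_i=i$. Then $\E\log\rho_1=-\infty$, and $\Sigma<\infty$ almost surely by the strong law.

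Let $d\ge2$. Put $Y_z=\log^+(1/\delta_z)$ if $I_d(X)=\infty$, and $Y_z=\log^+J_{\{z,z+\mathbf e_1\}}$ otherwise. Take the path of Lemma~\ref{lem:dominant}, and continue it by repeating the construction from $(n,\dots,n)$, then from $(2n,\dots,2n)$, and so on. Different pieces use disjoint parts of the environment, so their sequences of rates are i.i.d.

The path is a function of $(Y_z)$. Given this field, $V_i$ has mean at most
\[
C_0=\E[\log^+\delta\mid\delta\ge1]+\E[\log^+(1/J)\mid J\le1]<\infty,
\]
where conditioning on a null event gives $0$. By \eqref{eq:logs}, the sum of $\log\rho_i$ over one piece has mean at most $dn(C_\lambda+2C_0)-Kn$, which is negative for large $K$. The sum of the $V_i$ over the $l$th piece is almost surely $o(l)$. So the terms of $\Sigma$ decay exponentially, and $\Sigma<\infty$ almost surely.

In both cases the contact process survives with positive probability. The other two models are ordered by \eqref{eq:cp} and \eqref{eq:fk}.
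\end{proof}

\section{Disorder}\label{sec:disorder}

Independence of the environment plays no role in the main argument, so we state the result for fixed rates. The \emph{weight} of a site is
\[
w(x)=\log^+(1/\delta_x)+\max_{e\ni x}\log^+J_e .
\]

\begin{theorem}\label{thm:det}
For all $\Delta\ge2$, $K\ge1$ and $\mu>0$ there is $\lambda_0>0$ with the following property. Let $G$ be a connected graph with root $o$ and degrees at most $\Delta$. Suppose that for some $K'<\infty$,
\begin{equation}\label{eq:linear}
w(A)\le K|A|+K'\qquad\text{for all finite connected sets }A\ni o .
\end{equation}
Then $\theta_n(\lambda_0)\le e^{-\mu n}$ for all large $n$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
On $\Z^d$, the weight $w(x)$ is at most the sum of the $2d+1$ variables $\log^+(1/\delta_x)$ and $\log^+J_{\{x,x\pm\mathbf e_i\}}$. Each of these is i.i.d.\ as $x$ varies. By Lemma~\ref{lem:animals}, \eqref{eq:linear} holds almost surely with a non-random $K$. Now apply Theorem~\ref{thm:det}, monotonicity in $\lambda$, \eqref{eq:cp} and \eqref{eq:fk}.
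\end{proof}

We sketch the proof of Theorem~\ref{thm:det}. At stage $k$ we look at time intervals of length $B^k$. A set of strong sites carries a \emph{height}, which bounds the logarithmic cost of cutting all its lines within such an interval. In the next stage the interval is $B$ times longer, so there are many independent attempts and the height drops by one. During the longer interval the set can interact with sites one step further away, so it grows by one layer. Heights add when sets meet. Once its height is zero, a set is cut with probability at least $1/2$. From then on it is only a connector, and we remove it.

\subsection{Merging the strong sites}

Let $G=(V,E)$ be a finite connected graph and $h\colon V\to\{0,1,2,\dots\}$. Sites with $h(x)\ge1$ are called \emph{hubs}. We define successively coarser partitions $\cP_0,\cP_1,\dots$ of $V$ into \emph{blocks}, with heights $h_k\colon\cP_k\to\{0,1,2,\dots\}$.

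The blocks of $\cP_0$ are the singletons, and $h_0(\{x\})=h(x)$. A block $U\in\cP_k$ is \emph{active} if $h_k(U)\ge1$. We obtain $\cP_{k+1}$ by merging blocks along every edge that has at least one endpoint in an active block, and we set
\[
h_{k+1}(U')=\Big(\sum_{U\in\cP_k,\ U\subset U'}h_k(U)-1\Big)^+ .
\]
Let $U_k(x)$ be the block of $\cP_k$ containing $x$, and let
\[
j(x)=\min\{k:U_k(x)\text{ is inactive}\}
\]
be the \emph{rank} of $x$. The total height decreases while some block is active, so ranks are finite. Also $j(x)\ge h(x)$, and $j(x)=0$ exactly when $x$ is not a hub. Two adjacent hubs lie in the same block from stage $1$ on, so they have equal rank. By induction on $k$,
\begin{equation}\label{eq:count}
\#\{x\in U:j(x)>k\}\le2^kh_k(U)\qquad\text{for }U\in\cP_k .
\end{equation}
Indeed, the left side vanishes for an inactive block. For an active $U'\in\cP_{k+1}$ it is at most $2^k(h_{k+1}(U')+1)\le2^{k+1}h_{k+1}(U')$.

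A \emph{moat} is a pair $(k,U)$ with $U\in\cP_k$ active. It \emph{separates} two sites if $U$ contains exactly one of them. It \emph{expires} at the first stage $l>k$ at which the block containing $U$ is inactive. Let $D_j(x,y)$ be the number of moats that separate $x$ and $y$ and expire at stage $j$ or later. Each $D_j$ is a pseudometric, and $D_{j+1}\le D_j$.

\begin{lemma}\label{lem:moats}
\begin{enumerate}
\item[(i)] If $x$ and $y$ are adjacent, then $D_0(x,y)\le2$.
\item[(ii)] If $k\le j=j(x)$ and $y\notin U_k(x)$, then $D_j(x,y)\ge D_{j+1}(x,y)+k$.
\item[(iii)] If $j=j(x)$ and $y\in U_j(x)$, then $D_{j+1}(x,y)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adjacent sites that are separated by a moat of stage $k$ lie in one block at stage $k+1$. This gives (i). In (ii), the moats $(i,U_i(x))$ with $i<k$ separate $x$ and $y$ and expire exactly at stage $j$. In (iii), a separating moat $(k,U)$ has $k<j$ and $U\subset U_j(x)$, so it expires by stage $j$.
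\end{proof}

The next lemma links blocks to lattice animals. Its proof adapts the degree count of \cite{GW}. Put
\[
\Phi(A)=2\sum_{x\in A,\ h(x)\ge1}(h(x)+1).
\]

\begin{lemma}\label{lem:steiner}
Any two sites in the same block lie in a connected set $A$ with $|A|-1\le\Phi(A)$.
\end{lemma}

\begin{proof}
We prove a stronger statement by induction on $k$. Let $U\in\cP_k$ and take a list of $r$ sites of $U$, with repetitions allowed, where $r\ge1$ if $U$ is active and $r\ge2$ otherwise. Then there is a connected set $A\subset U$ that contains the listed sites and satisfies
\begin{equation}\label{eq:gw}
|A|-1\le\Phi(A)-2h_k(U)-2\cdot\1\{U\text{ active}\}+(r-2)k .
\end{equation}
The lemma follows by taking $r=2$.

For $k=0$ both sides vanish. Let $U'\in\cP_{k+1}$ contain $m$ active blocks of $\cP_k$. If $m=0$, then $U'$ is an inactive block of $\cP_k$, and \eqref{eq:gw} is inherited because $r\ge2$.

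Let $m\ge1$. Among the edges along which the blocks in $U'$ were merged, choose a spanning tree of these blocks. Repeatedly delete inactive leaves that contain no listed site. Let $U_1,\dots,U_N$ be the remaining blocks, and root the tree at an active one. No tree edge joins two inactive blocks. So each inactive block is a leaf containing a listed site, or has an active child. There are therefore at most $r+m-1$ inactive blocks, and
\[
N-1\le2m-2+r .
\]
In $U_i$, list the given sites that lie in $U_i$ and the endpoints in $U_i$ of the tree edges. The length $r_i$ of this list is at least $1$, and at least $2$ if $U_i$ is inactive. Also $\sum_i(r_i-2)=r-2$. Let $A$ be the union of the sets provided by the induction hypothesis. It is connected. Since $\sum_ih_k(U_i)=h_{k+1}(U')+1$,
\begin{align*}
|A|-1&\le\Phi(A)-2\big(h_{k+1}(U')+1\big)-2m+(r-2)k+(N-1)\\
&\le\Phi(A)-2h_{k+1}(U')-2+(r-2)(k+1). \qedhere
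\end{align*}
\end{proof}

\subsection{Coarse graining}

Keep $G$ and $h$ as above, and let $b\ge2$ and $p\in(0,1)$. The \emph{discrete model} is independent bond percolation on $V\times\Z$ with two kinds of edges.
\begin{itemize}
\item \emph{Strong edges.} For a hub $x$, the edge from $(x,t)$ to $(x,t+1)$ is closed with probability $b^{-h(x)}$. For adjacent hubs $x,y$, the edge from $(x,t)$ to $(y,t)$ is always open.
\item \emph{Links.} In addition, any two neighbours in the product graph $G\times\Z$ are joined by an edge that is open with probability $p$.
\end{itemize}

\begin{proposition}\label{prop:discrete}
For all $\Delta$, $b\ge2$ and $\gamma\in(0,1/2]$ there is $p>0$ with the following property. Let $G$ have degrees at most $\Delta$ and let $o\in V$. Let $\partial\subset V$ contain no hub and be disjoint from $U_{j(o)}(o)$. Then, in the discrete model,
\[
\Pq\big((o,0)\leftrightarrow\partial\times\Z\big)\le\gamma^{j(o)} .
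\]
\end{proposition}

We prove the proposition in Section~\ref{sec:renorm}. First we deduce the theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Put $M=8K$, $b=2e^{\Delta+2M}$ and $\gamma=\min\{1/2,e^{-6\mu}\}$. Take $p$ from Proposition~\ref{prop:discrete} for the degree bound $\Delta+1$. Choose first $\tau\ge1$ and then $\lambda_0\le1$ such that
\begin{equation}\label{eq:tau}
\exp(-\tau e^{-M})+\Delta(\lambda_0\tau e^M)^{1/4}\le p .
\end{equation}
Restrict $G$ to the ball of radius $n$ around $o$ and let $N=\lfloor n/5\rfloor$. Define
\[
h(x)=\lfloor w(x)/M\rfloor+N\,\1\{x=o\}.
\]
Then $w(x)\le2Mh(x)$ for hubs and $w(x)<M$ for all other sites.

\emph{Comparison with the discrete model.} An \emph{island} is a connected component of the set of hubs, or a single site that is not a hub. For an island $Q$, the cell $Q\times[l\tau,(l+1)\tau]$ is \emph{crossed} if a path inside it joins its bottom to its top. For an edge $\{x,y\}$ between different islands, the square $\{x,y\}\times\{l,l+1\}$ is \emph{marked} if the edge has a bridge during $[l\tau,(l+1)\tau]$. All these events are independent.

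In $G\times\Z$, open the horizontal edges inside islands, the vertical edges of crossed cells, and the four sides of marked squares. A space-time path stays in one cell between successive visits to times in $\tau\Z$ or to bridges between islands. So if it leads from $(o,0)$ to distance $n$, then so does an open path in $G\times\Z$.

A square is marked with probability at most $\lambda_0\tau e^M$. We can dominate this by opening its sides independently with probability $(\lambda_0\tau e^M)^{1/4}$ each, and an edge is a side of at most $\Delta$ squares. The cell of a non-hub is crossed with probability at most $\exp(-\tau e^{-M})$. By \eqref{eq:tau}, these two sources of open edges are dominated by the links.

Let $Q$ be an island of hubs, and put $s_x=\exp(-\max_{e\ni x}\log^+J_e)\le1$. Suppose that every $x\in Q$ has a cut in $(0,s_x)$, and that no edge $\{x,y\}\subset Q$ has a bridge in $[0,\max\{s_x,s_y\}]$. Then the cell $Q\times[0,\tau]$ is not crossed. Since $J_{\{x,y\}}\max\{s_x,s_y\}\le1$, this event has probability at least
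\[
\prod_{x\in Q}\tfrac12e^{-w(x)}e^{-\Delta}\ge b^{-h(Q)} .
\]
The right side is the probability that all strong vertical edges of the cell are closed. Hence $\theta_n(\lambda_0)$ is at most the probability that $(o,0)$ is connected to distance $n$ in the discrete model.

\emph{Application of the proposition.} Attach a new leaf to each site at distance $n$. Let $\partial$ be the set of these leaves, put $h=0$ on $\partial$, and form the blocks in the enlarged graph. Then
\[
p\,\theta_n(\lambda_0)\le\Pq\big((o,0)\leftrightarrow\partial\times\Z\big).
\]
Suppose that some block contains both $o$ and a site of $\partial$. Apply Lemma~\ref{lem:steiner} and delete the new leaves from the resulting set. We get a connected set $A\ni o$ in the original graph with
\[
n\le|A|\le\Phi(A)\le\frac{4w(A)}M+2N+2\le\frac{|A|}2+\frac{K'}{2K}+2N+2 .
\]
This implies $n\le4N+4+K'/K$, which is false for large $n$. So the proposition applies. As $j(o)\ge N$, it gives $\theta_n(\lambda_0)\le\gamma^N/p\le e^{-\mu n}$ for large $n$.
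\end{proof}

\subsection{The renormalisation}\label{sec:renorm}

We now prove Proposition~\ref{prop:discrete}. Fix the constants
\[
R=\lceil2eb\rceil,\qquad B=2R,\qquad T_k=B^k,\qquad a=B^4/\gamma,\qquad\eps=\frac1{2200B^2},\qquad p=\frac\eps{2(\Delta a^2+8)} .
\]
Let $H_j=\{x\in V\setminus\partial:j(x)\ge j\}$. These are the dominant sites of stage $j$. A \emph{group of rank $j$} is a non-empty intersection of $H_j\setminus H_{j+1}$ with a block of $\cP_j$. That block is inactive, so it contains no other site of $H_j$. A strong edge with one end over a group has both ends over that group. A group $S$ of rank $j$ satisfies
\begin{equation}\label{eq:size}
|S|\le2^j\le T_j .
\end{equation}
This is clear for $j=0$. For $j\ge1$ it follows from \eqref{eq:count} with $k=j-1$, because the heights that merge into an inactive block sum to at most $1$.

\paragraph{The long-range models.}
Model $j$ is independent percolation on $(H_j\cup\partial)\times\Z$. It has the strong edges over $H_j$ and one link for each pair of vertices. Links with both ends over $\partial$ are irrelevant and are discarded. Model $0$ is the discrete model. Model $j+1$ is obtained from model $j$ by removing $(H_j\setminus H_{j+1})\times\Z$ as in Lemma~\ref{lem:remove}, and combining each new edge with the old link between the same vertices.

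All these models are invariant under shifts in time. Let $\nu_j(x,y,t)$ be the probability that the link from $(x,0)$ to $(y,t)$ is open in model $j$, and put
\[
\eps_j=\max_{x\in H_j}\ \sum_{y\in H_j\cup\partial}\ \sum_{t\in\Z}\nu_j(x,y,t)\,(1+|t|)^2\,a^{D_j(x,y)} .
\]
By Lemma~\ref{lem:moats}(i) and the choice of $p$, we have $\eps_0\le\eps/2$. Our aim is to show that $\eps_j\le\eps$ for all $j\le j(o)$.

\paragraph{The lifetime of a group.}
For a group $S$ of rank $j$ and $x,y\in S$, let $\psi_S(x,y,t)$ be the probability that $(x,0)$ and $(y,t)$ are connected inside $S\times\Z$ in model $j$.

\begin{lemma}\label{lem:life}
If $\eps_j\le\eps$, then every group $S$ of rank $j$ satisfies
\[
\max_{x\in S}\sum_{y\in S}\sum_{t\in\Z}\psi_S(x,y,t)\,(1+|t|)^2\le528\,B^{4j}.
\]
\end{lemma}

\begin{proof}
We consider only edges inside $S\times\Z$. The \emph{duration} of an edge is the difference between the times of its ends. For $k\ge1$, call a link \emph{$k$-small} if its duration is at most $T_{k-1}$ and its ends lie over the same block of $\cP_k$. No link is $0$-small.

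A path \emph{crosses} a time interval $[s,s']$ if it leads from a time $\le s$ to a time $\ge s'$. An edge with times $t\le t'$ \emph{overlaps} $[s,s']$ if $t<s'$ and $t'>s$. Every crossing contains a crossing all of whose edges overlap the interval.

\emph{Step 1: cutting the group.} Let $j\ge1$. For $k\le j$ and a block $U\in\cP_k$ that meets $S$, let $q_k(U)$ be the probability that no path of open strong edges and open $k$-small links in $(S\cap U)\times\Z$ crosses $[0,T_k]$. Put $\beta_k=\log b+1-2^{-k}$. We claim that
\begin{equation}\label{eq:q}
q_k(U)\ge\min\big\{\tfrac12,\ e^{-\beta_kh_k(U)}\big\}.
\end{equation}
For $k<j$ the block $U$ is active, so the minimum equals its second term. For $k=0$ we have $q_0(\{x\})=b^{-h(x)}$, as required.

Assume \eqref{eq:q} for some $k<j$. Let $U'\in\cP_{k+1}$ meet $S$, and write $h'=h_{k+1}(U')$. The heights of the blocks of $\cP_k$ in $U'$ sum to $h'+1$. By \eqref{eq:count}, $|S\cap U'|\le2^k(h'+1)$. Call an interval $I$ of length $T_k$ \emph{good} if
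\begin{itemize}
\item[(A)] for no block $U\in\cP_k$ in $U'$ is $I$ crossed in $(S\cap U)\times\Z$ by open strong edges and open $k$-small links;
\item[(B)] every link over $S\cap U'$ that overlaps $I$ and is $(k+1)$-small but not $k$-small is closed.
\end{itemize}
A good interval is not crossed in $(S\cap U')\times\Z$ by open strong edges and open $(k+1)$-small links. Indeed, by (B) every such edge that overlaps $I$ is strong or $k$-small, and it lies over a single block of $\cP_k$. For horizontal strong edges this holds because they never overlap $I$ if $k=0$, and lie over a single block if $k\ge1$. A crossing made of overlapping edges would thus contradict (A).

By independence, (A) has probability at least $e^{-\beta_k(h'+1)}$. To estimate (B), consider a link from $(x,0)$ to $(y,t)$, with $t\ge0$, that is not $k$-small. At most $T_k+t$ of its time shifts overlap $I$, and
\begin{equation}\label{eq:overlap}
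T_k+t\le\frac{2B^2}{T_k}\,(1+t)^2\,a^{D_j(x,y)} .
\end{equation}
This is clear if $k=0$. If $k\ge1$ and $t>T_k/B$, then $T_k+t\le2Bt\le2B^2t^2/T_k$. In the remaining case $y\notin U_k(x)$, and Lemma~\ref{lem:moats}(ii) gives $a^{D_j(x,y)}\ge a^k\ge T_k^2$.

By \eqref{eq:overlap}, the probabilities of the links in (B) sum to at most
\[
\frac{2B^2\eps}{T_k}\,2^k(h'+1)\le2^{-k-2}(h'+1).
\]
Each of them is at most $1/2$. So (B) has probability at least $\exp(-2^{-k-1}(h'+1))$. The events (A) and (B) are independent, and $I$ is good with probability at least $u=e^{-\beta_{k+1}(h'+1)}$.

The $R$ intervals $[2iT_k,(2i+1)T_k]$ with $0\le i<R$ lie in $[0,T_{k+1}]$. No edge of duration at most $T_k$ overlaps two of them, so they are good independently. Since $R\ge2e^{\beta_{k+1}}$,
\[
q_{k+1}(U')\ge1-e^{-Ru}\ge\tfrac12\min\{1,Ru\}\ge\min\big\{\tfrac12,\ e^{-\beta_{k+1}h'}\big\}.
\]
This proves \eqref{eq:q}.

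\emph{Step 2: small links.} Write $T=T_j$. Define $\psi^\circ$ like $\psi_S$, but using only strong edges and $j$-small links. If $j\ge1$, the block of $\cP_j$ containing $S$ has height $0$. By \eqref{eq:q}, each interval $[2iT,(2i+1)T]$ is then crossed by such edges with probability at most $1/2$, independently for different $i$. The same holds for the reflected intervals. Hence
\[
\psi^\circ(x,y,t)\le2^{-\lfloor|t|/(2T)\rfloor}.
\]
This also holds for $j=0$, when there are no such edges. With \eqref{eq:size} we get, for every $x\in S$,
\begin{equation}\label{eq:short}
\sum_{y,t}\psi^\circ(x,y,t)\Big(1+\frac{|t|}T\Big)^2\le4T|S|\sum_{i\ge0}(2i+3)^22^{-i}\le264\,T^2 .
\end{equation}

\emph{Step 3: the other links.} If a link over $S$ is not $j$-small, then $j=0$ or its duration $|t|$ exceeds $T/B$. In both cases $(1+|t|/T)^2\le4B^2(1+|t|)^2/T^2$. With the weight $(1+|t|/T)^2$, the probabilities of such links at a given vertex therefore sum to at most $4B^2\eps/T^2$.

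Split a self-avoiding open path at these links and apply the BK inequality. The weight $(1+|t|/T)^2$ is submultiplicative, so \eqref{eq:short} gives
\[
\sum_{y,t}\psi_S(x,y,t)\Big(1+\frac{|t|}T\Big)^2\le264\,T^2\sum_{i\ge0}(1056\,B^2\eps)^i\le528\,T^2 .
\]
The lemma follows, since $1+|t|\le T(1+|t|/T)$.
\end{proof}

\paragraph{Removing the groups.}
A path that enters a group of rank $j$ gains the factor $528B^{4j}$ of Lemma~\ref{lem:life}. To get there it must cross $j$ moats that expire at stage $j$. These moats are not counted in $D_{j+1}$, so they can pay for the gain.

\begin{proof}[Proof of Proposition~\ref{prop:discrete}]
Let $j<j(o)$ and suppose that $\eps_j\le\eps$. Give a displacement from $(x,s)$ to $(y,t)$ the submultiplicative weight $(1+|t-s|)^2a^{D_{j+1}(x,y)}$.

Consider a self-avoiding open path of model $j$ that starts over $H_{j+1}$, ends over $H_{j+1}\cup\partial$, and has its inner vertices over $H_j\setminus H_{j+1}$. If it has inner vertices, it consists of $i\ge1$ visits to groups of rank $j$, each preceded by a link that enters the group from another site of $H_j$, and of one final link. We bound the weighted sum over the endpoint of each piece.
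\begin{itemize}
\item An entering link starts outside the block of the group that it enters. By Lemma~\ref{lem:moats}(ii) with $k=j$, these links contribute at most $a^{-j}\eps_j$.
\item Inside a group $D_{j+1}$ vanishes, by Lemma~\ref{lem:moats}(iii). By Lemma~\ref{lem:life}, a visit contributes at most $528B^{4j}$.
\item The final link contributes at most $\eps_j$.
\end{itemize}
The old links contribute at most $\eps_j$ to $\eps_{j+1}$. The BK inequality now gives
\[
\eps_{j+1}\le\eps_j\sum_{i\ge0}\big(528\,B^{4j}a^{-j}\eps_j\big)^i\le\frac{\eps_j}{1-528\cdot2^{-j}\eps_j}.
\]
Thus $1/\eps_{j+1}\ge1/\eps_j-528\cdot2^{-j}$. By induction,
\[
1/\eps_j\ge2/\eps-1056\ge1/\eps\qquad\text{for all }j\le j(o).
\]

Now let $j=j(o)$ and let $S$ be the group of $o$. By Lemma~\ref{lem:remove}, it suffices to bound the probability of $(o,0)\leftrightarrow\partial\times\Z$ in model $j$. An open path to $\partial\times\Z$ leaves $S\times\Z$ along a link from a site $x\in S$ to a site $y\in(H_j\setminus S)\cup\partial$. By the assumption on $\partial$, we have $y\notin U_j(o)$. So $D_j(x,y)\ge j$ by Lemma~\ref{lem:moats}(ii). The link is independent of the edges inside $S\times\Z$. The probability is therefore at most
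\[
528\,B^{4j}\cdot a^{-j}\eps\le\gamma^j . \qedhere
\]
\end{proof}

\appendix
\section{Linear growth of lattice animals}

We prove the almost sure bound that was used for Theorem~\ref{thm:main}(a). See \cite{BSV1} for the sharp criterion for greedy lattice animals.

\begin{lemma}\label{lem:animals}
Let $(Y_z)_{z\in\Z^d}$ be i.i.d.\ and non-negative with $I_d(Y_0)<\infty$. There is a constant $K$ such that, almost surely, $Y(A)-K|A|$ is bounded above over all finite connected sets $A\ni0$.
\end{lemma}

\begin{proof}
For $d=1$ this is the strong law, so let $d\ge2$. There is $C=C(d)$ such that for all $k\ge0$, $\kappa\in(0,1]$ and unit vectors $v$,
\begin{equation}\label{eq:cone}
\sum_{u\in\Z^d}e^{-2^{-k}(|u|-u\cdot v+\kappa|u|)}\le C2^{kd}\kappa^{-(d+1)/2},\qquad
\sum_{u\in\Z^d}e^{-2^{-k}|u|}\le C2^{kd}.
\end{equation}
Indeed, the exponents are $3$-Lipschitz in $u$, so the sums are comparable to integrals. In polar coordinates the first integral is a constant times
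\[
2^{kd}\int_0^\pi(1-\cos\phi+\kappa)^{-d}\sin^{d-2}\phi\,d\phi=O\big(2^{kd}\kappa^{-(d+1)/2}\big).
\]
With $p_k,g_k$ as in \eqref{eq:gk}, put $\kappa_k=C_1g_k+2^{-k}$, where $C_1$ is so large that
\begin{equation}\label{eq:quarter}
e^2p_k\,C2^{kd}\kappa_k^{-(d+1)/2}\le\tfrac14 .
\end{equation}
Then $\sum_k\kappa_k<\infty$. Fix $k_0$ with $\kappa_k\le1$ for $k\ge k_0$.

A \emph{tour} is a finite sequence of sites, each labelled by an integer $k\ge k_0$. It is \emph{present} if its sites are distinct and each site $z$ with label $k$ has $2^k\le Y_z<2^{k+1}$. Let $N_k$ be the number of sites with label $k$, and $N_{>k}=\sum_{l>k}N_l$. Let $L_k$ be the Euclidean length of the closed polygon that starts at $0$ and visits the sites with label at least $k$ in order. The sequence $(L_k)$ is non-increasing. Put
\[
F_k=2N_k-N_{>k}-2^{-k}(L_k-L_{k+1}+\kappa_kL_k),
\]
which depends only on the sites with label at least $k$. Let $Z_k$ be the sum of $\exp(\sum_{i\ge k}F_i)$ over the non-empty present tours with all labels at least $k$.

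A tour is present with probability at most $\prod_ip_i^{N_i}$. We bound $\E Z_k$ by summing over the sites label by label. Suppose that the sites with label greater than $i$ are fixed and $N_{>i}\ge1$. Their polygon has $N_{>i}+1\le2N_{>i}$ sides. Take a side with direction $v$, chosen arbitrarily if the side has length zero. Inserting $N$ sites with label $i$ divides it into increments $u_0,\dots,u_N$. Its contribution to $L_i-L_{i+1}+\kappa_iL_i$ is
\[
\sum_{l=0}^N\big(|u_l|-u_l\cdot v+\kappa_i|u_l|\big).
\]
Drop the last summand, which is non-negative, and sum over $u_0,\dots,u_{N-1}$ and $N$. By \eqref{eq:cone} and \eqref{eq:quarter}, each side gives a factor of at most $\sum_N4^{-N}=4/3$. So the sum of $p_i^{N_i}e^{F_i}$ over all insertions is at most $(16/(9e))^{N_{>i}}\le2/3$.

If $m$ is the largest label, then $L_{m+1}=0$. The second bound in \eqref{eq:cone} shows that the sites with label $m$ contribute at most $\sum_{N\ge1}(e^2p_mC2^{md})^N\le2e^2Cg_m^{(d+1)/2}$. Hence
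\[
\sum_{k\ge k_0}\E Z_k\le2e^2C\sum_{k\ge k_0}\sum_{m\ge k}(2/3)^{m-k}g_m^{(d+1)/2}<\infty .
\]
Almost surely all $Z_k$ are finite and only finitely many exceed $1$. Thus $\Xi=\sum_{k\ge k_0}2^k\log^+Z_k$ is finite.

Every present tour satisfies $\sum_{i\ge k}F_i\le\log^+Z_k$ for all $k\ge k_0$. Multiply this inequality by $2^{k_0}$ for $k=k_0$ and by $2^{k-1}$ for $k>k_0$, and add up. We get $\sum_i2^iF_i\le\Xi$. Since $\sum_i2^iN_{>i}\le\sum_i2^iN_i$, it follows that
\[
\sum_{i\ge k_0}2^iN_i\le\Big(1+\sum_{i\ge k_0}\kappa_i\Big)L_{k_0}+\Xi .
\]
A finite connected set $A\ni0$ is covered by a closed walk from $0$ of length at most $2|A|$. List the sites $z\in A$ with $Y_z\ge2^{k_0}$ in the order of their first visits. With the appropriate labels this is a present tour with $L_{k_0}\le2|A|$. Therefore
\[
Y(A)\le2^{k_0}|A|+2\sum_{i\ge k_0}2^iN_i\le\Big(2^{k_0}+4+4\sum_{i\ge k_0}\kappa_i\Big)|A|+2\Xi . \qedhere
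\]
\end{proof}

\end{document}
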